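# Quasi-Periodic and Almost Periodic Solutions of the Nonlinear Quantum Harmonic Oscillator Without External Parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the cubic Schrödinger equation with harmonic potential, on $\mathbb R$ and on $\mathbb R^3$, has KAM tori of every finite dimension, as well as invariant tori of infinite dimension. No multiplier or other parameter is added to the equation. The tori accumulate on every ground state in the defocusing case, and on those of small mass in the focusing case.

**Contents**

1. Introduction and statement of the theorem
2. The nonlinear Hamiltonian in the Hermite basis
3. Normal forms at fixed dimension
4. Frequency estimates and the choice of a new mode
5. Proof of the Theorem

## 1. Introduction and statement of the theorem

A Bose–Einstein condensate in a harmonic trap is described by the Gross–Pitaevskii equation
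$$i\partial_tu=\tfrac12(-\Delta+|x|^2)u+\sigma|u|^2u,\qquad x\in\mathbb R^d,\quad\sigma=\pm1.\tag{1.1}$$
Without the cubic term, all solutions are periodic with a common period. A basic question for KAM theory is whether (1.1) has recurrent solutions with many independent frequencies. There are two obstacles. The eigenvalues are equally spaced, so the equation is completely resonant at $u=0$. Moreover the nonlinearity is not smoothing, and its coefficients in the Hermite basis decay slowly.

Wang [W] proved stability of the linear oscillator under a small, localized, quasi-periodic potential, as a step toward the nonlinear equation with a Hermite multiplier. Grébert and Thomann [GT] then constructed quasi-periodic solutions for $d=1$ after adding a typical small potential, and noted that their result leaves out (1.1) itself. Here we treat (1.1) itself, for $d=1$ and $d=3$.

*Ground states and invariant tori*

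All functions of $x$ are radial, which means even when $d=1$. The Schwartz space is denoted by $\mathcal S$. For $0<m<m_*$, let $\varphi_m>0$ be the ground state of mass $\|\varphi_m\|_{L^2}^2=m$. If $\sigma=1$, this is the positive minimizer of the energy, and $m_*=\infty$. If $\sigma=-1$, it is the standing wave bifurcating from the Gaussian, and $m_*$ is a small constant.

An *invariant torus* of dimension $n\le\infty$ is a continuous injection $U:\mathbb T^n\to\mathcal S$, with rationally independent frequencies $\omega\in\mathbb R^n$, such that $U(\theta+\omega t)$ solves (1.1) for every $\theta$. Here $\mathbb T^\infty$ has the product topology.

For finite $n$, we call it a *KAM torus* if $U$ is an analytic embedding, $\omega$ is Diophantine, and the linearized equation on the radial energy space is conjugate, by a quasi-periodic change of variables, to
$$\dot\theta=M(\omega t)y,\qquad\dot y=0,\qquad i\dot z_a=\Omega_az_a\quad(\Omega_a\in\mathbb R).$$
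In particular a KAM torus is linearly stable.

**Theorem.** *Let $d\in\{1,3\}$, $\sigma=\pm1$ and $0<m<m_*$. Let $\mathcal U$ be any neighborhood in $\mathcal S$ of the circle $\{e^{i\theta}\varphi_m\}$.*

*(i) For every finite $n\ge2$, $\mathcal U$ contains a family of KAM tori of dimension $n$ whose frequencies form a set of positive measure in $\mathbb R^n$.*

*(ii) $\mathcal U$ contains invariant tori of infinite dimension. They accumulate on each torus of the families in (i).*

**Corollary.** *Equation (1.1) has smooth quasi-periodic solutions with any number of independent frequencies. It also has smooth almost periodic solutions which are not quasi-periodic. All their Sobolev norms are bounded in time. Their mass can be arbitrarily small and, if $\sigma=1$, arbitrarily large.*

*A sketch of the proof*

We start from the ground states, not from $u=0$. For almost every $m$, the frequencies of small oscillations about $\varphi_m$ are nonresonant. We then excite one further mode at a time. This induction goes back to Pöschel [P]. Berti and Biasco [BB] carried out finitely many steps with internal parameters. Bernier, Grébert and Robert [BGR] carried out infinitely many on the circle, with a Birkhoff normal form between consecutive KAM steps. We follow their outline, but their regularizing transformation is not available here. Three observations replace it.

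First, let $h_a$ be the eigenfunctions of the oscillator and $w_a=\|h_a\|_{L^4}$. The quartic energy is analytic on the large space $\sum w_a|z_a|<\infty$. Solving a homological equation gains a factor $\langle a-b\rangle^{-1}$, as in [GIP, GT], and the resulting flows act on this space. So a supremum bound on the Hamiltonian carries all the decay we need.

Second, a high mode decouples in the sense of Brezis and Lieb [BL]:
$$\int|u+vh_j/w_j|^4-\int|u|^4\to|v|^4\qquad(j\to\infty).$$
This limit survives all our changes of variables, and it gives the twist condition at every step.

Third, complete resonance leaves divisors whose integer parts cancel. To exclude them, we prove that on every torus of the construction the shifts $\Omega_j-j$ of the normal frequencies are eventually strictly monotone (with the normalization of section 2).

*Some perspectives*

The tori in (ii) involve a sparse set of modes, and we make no claim about tori of full dimension. Linear stability is asserted only within the radial class. The symmetry assumption makes the spectrum simple and removes the motion of the center of mass, whose frequency is exactly resonant at every mass. For $d=2$ the radial breathing mode has the same defect [PR], and our proof does not cover that dimension.

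*Some related results*

Besides [GT], quasi-periodic solutions of modified versions of (1.1) were obtained by Kuksin [Ku], for a smoothing nonlinearity, and by Liu, Qi and Shi [LQS], in higher dimensions with a Hermite multiplier. We know of no earlier construction of KAM tori of arbitrary dimension for (1.1).

On an interval, the theory without external parameters begins with Kuksin and Pöschel [KP]. Large tori near an integrable equation appear in [BKM]. Infinite dimensional tori with external parameters were constructed in [P, Bo]. Without them, they were obtained in [BGR] and then in [BP, H, WY], for equations on the circle; the tori of [BP] have full dimension. The Theorem concerns an unbounded domain, includes three space dimensions, and for $\sigma=1$ requires neither small amplitude nor a nearby integrable equation.

## 2. The nonlinear Hamiltonian in the Hermite basis

Replacing $u(t)$ by $\sqrt2e^{-idt/2}u(2t)$ turns (1.1) into
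$$i\partial_tu=Hu+\sigma|u|^2u,\qquad H=\tfrac14(-\Delta+|x|^2-d).\tag{2.1}$$
We work with (2.1) from now on. Let $\psi_\alpha$ be the normalized Hermite functions on $\mathbb R$. An orthonormal radial basis with $Hh_a=ah_a$, $a\ge0$, is
$$h_a=\psi_{2a}\quad(d=1),\qquad h_a(x)=\frac{\psi_{2a+1}(|x|)}{\sqrt{2\pi}\,|x|}\quad(d=3).$$

*Integrals of products of Hermite functions*

We use the following classical consequences of the Plancherel–Rotach asymptotics [S, §8.22], [T, §1.5]. The last one holds locally uniformly in $x$:
$$\begin{gathered}|\psi_\alpha(x)|\lesssim\langle\alpha\rangle^{-1/4}\langle x\rangle^{1/2},\qquad\int\psi_\alpha^4\asymp\langle\alpha\rangle^{-1/2}\log(2+\alpha),\\ \alpha^{1/4}\psi_\alpha(x)=2^{1/4}\pi^{-1/2}\cos\big(\sqrt{2\alpha+1}\,x-\alpha\pi/2\big)+o(1).\end{gathered}\tag{2.2}$$

This gives the size of $w_a=\|h_a\|_{L^4}$ for $d=1$. For $d=3$ we have
$$w_a^4=\pi^{-1}\int_0^\infty\psi_{2a+1}^4\,x^{-2}dx\asymp\langle a\rangle^{-1/2}.$$
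Indeed, on $[1,\infty)$ use $\psi_{2a+1}^2\lesssim a^{-1/2}x$ and the $L^2$ normalization. On $[0,1]$ use $|\psi_{2a+1}|\lesssim\min(a^{-1/4},a^{1/4}x)$, which follows from (2.2) and the recurrence for $\psi_\alpha'$. The region $x\asymp a^{-1/2}$ gives the lower bound.

Hence in both dimensions
$$\langle a\rangle^{-1/8}\lesssim w_a\lesssim\langle a\rangle^{-1/10},\qquad w_a\asymp w_b\ \text{ if }a\asymp b,\qquad\lim_{|b|\to\infty}\sum_a\frac{w_a^2}{\langle a-b\rangle}=0.\tag{2.3}$$

**Lemma 2.1.** *Let $V\in\mathcal S$ be radial. Put $V_{ab}=\int Vh_ah_b$ and $V_{-1,b}=0$. Then*
$$|V_{ab}|\lesssim\langle a\rangle^{-1/4}\langle b\rangle^{-1/4},\qquad|V_{a,b+1}-V_{a-1,b}|\lesssim\langle a+b\rangle^{-3/2},$$
*with constants controlled by a seminorm of $V$. Moreover*
$$\lim_{a\to\infty}a^{3/2}(V_{a+1,a+1}-V_{aa})=-\frac1{4\pi}\int_{\mathbb R}V,$$
*where the integral is taken along a line through the origin.*

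*Proof.* For $V\in\mathcal S(\mathbb R)$ write $V[\alpha,\beta]=\int V\psi_\alpha\psi_\beta$. Thus $V_{ab}$ is $V[2a,2b]$ or $V[2a+1,2b+1]$, and (2.2) gives the first bound. Commuting $V$ with the creation and annihilation operators gives
$$\sqrt2(\alpha-\beta)V[\alpha,\beta]=\sqrt\alpha\,V'[\alpha-1,\beta]-\sqrt\beta\,V'[\alpha,\beta-1],$$
$$V[\alpha+1,\beta+1]-V[\alpha,\beta]=\frac{\frac12(\sqrt{\alpha+1}-\sqrt{\beta+1})^2\,V[\alpha,\beta]+(\frac12xV'+\frac14V'')[\alpha,\beta]}{\sqrt{(\alpha+1)(\beta+1)}}.$$
Iterating the first identity improves the first bound by any power of $\langle\sqrt\alpha-\sqrt\beta\rangle^{-1}$. Two applications of the second identity then give the second bound.

By (2.2) and the Riemann–Lebesgue lemma, $\pi\sqrt{2\alpha}\,V[\alpha,\alpha]\to\int V$. Since $\int(\frac12xV'+\frac14V'')=-\frac12\int V$, the limit follows as well. $\square$

*Phase spaces*

With $u=\sum z_ah_a$, the Hamiltonian of (2.1) is
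$$\mathcal E=\sum_a az_a\bar z_a+\frac\sigma2\int u^2\bar u^2.$$
We regard $z_a$ and $\bar z_a$ as independent complex variables. Given a set $S$ of $n$ modes, we use coordinates $\xi=(\theta,y,\zeta)$, with $n$ angles $\theta$, $n$ actions $y$, and $\zeta=(z_a,\bar z_a)_{a\notin S}$. The original phase space corresponds to $S=\emptyset$. Put
$$\|\zeta\|=\sum w_a(|z_a|+|\bar z_a|),\qquad\|\zeta\|_X^2=\sum\langle a\rangle(|z_a|^2+|\bar z_a|^2).$$
Adding $|\theta|+|y|$ to these norms gives spaces $E$ and $X$. By (2.3), the energy space $X$ embeds in $E$. Let
$$D(s,r)=\{|\operatorname{Im}\theta|<s,\ |y|<r,\ \|\zeta\|<r\},$$
and write $|G|$ for the supremum of a function on the domain in use.

The vector field $X_F$ is given by
$$\dot\theta=\partial_yF,\qquad\dot y=-\partial_\theta F,\qquad\dot z=-i\partial_{\bar z}F,\qquad\dot{\bar z}=i\partial_zF,$$
and $\{G,F\}=dG\cdot X_F$. The symplectic form is continuous on $X$.

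The monomial $e^{ik\cdot\theta}y^\beta z^\alpha\bar z^{\alpha'}$ has *degree* $2|\beta|+|\alpha|+|\alpha'|$ and *index* $(k,\ell)$, where $\ell=\alpha'-\alpha$. It is *normal* if $(k,\ell)=0$, and *neutral* if $\sum k_i+\sum\ell_a=0$. We write $P^{(q)}$ for the part of $P$ of degree $q$, and $[P]$ for its normal part.

All Hamiltonians will be real at real points and invariant under the gauge action
$$(\theta,z,\bar z)\mapsto(\theta+t(1,\dots,1),e^{-it}z,e^{it}\bar z).$$
So only neutral monomials occur. When there are parameters, reality is required only for real values of them.

*Behavior at high modes*

For $v\in\mathbb C^2$, let $v^b$ be the vector whose only nonzero coordinates are $(z_b,\bar z_b)=v/w_b$. A bounded holomorphic function $G$ on $D(s,r)$ has *profile* $g$ if, for each $\xi$ and all small $v$,
$$G(\xi+v^b)-G(\xi)\to g(v)\qquad(b\to\infty).$$
By Vitali's theorem this then holds whenever $|v_1|+|v_2|<r-\|\zeta\|$, and it may be differentiated in $v$ and in finitely many coordinates.

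We call $G$ *flat* if $g=0$. We call it a *perturbation* if $g=\frac\sigma2(v_1v_2)^2$. Profiles pass to uniform limits. Homogeneous parts and Fourier coefficients are averages over rotations, so for a perturbation $P$ the part $P^{(4)}$ is a perturbation and the other $P^{(q)}$ are flat. For the same reason, the part of $P$ that is at most quadratic in the modes outside a given finite set is flat.

A bounded holomorphic map $\Phi$ between such phase spaces is *admissible* if it is real, commutes with the gauge action, restricts to a holomorphic symplectic map of the spaces $X$, and satisfies
$$\|\Phi(\xi+v^b)-\Phi(\xi)-v^b\|\to0\qquad(b\to\infty).\tag{2.4}$$
Bounded holomorphic maps are locally Lipschitz. Therefore compositions of admissible maps are admissible, and $G\circ\Phi$ has the same profile as $G$.

**Lemma 2.2.** *The function $\frac\sigma2\int u^2\bar u^2$ is a perturbation on every ball of $E$.*

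*Proof.* It is bounded because $E$ maps continuously into $L^4\times L^4$. The functions $h_b/w_b$ have $L^4$ norm one. By Lemma 2.1 and (2.3) they tend to zero in $L^2_{\rm loc}$, hence in $L^3_{\rm loc}$. Expand $\int(u+v_1h_b/w_b)^2(\bar u+v_2h_b/w_b)^2$. The mixed terms tend to zero when $u,\bar u$ are bounded and compactly supported, and so, by density, for all $u,\bar u\in L^4$. $\square$

## 3. Normal forms at fixed dimension

Throughout,
$$N=\omega\cdot y+\sum_{a\notin S}\Omega_az_a\bar z_a,\qquad\Omega_a=a+c_a,$$
with $c_a$ bounded. The *divisor* of a monomial of index $(k,\ell)$ is $k\cdot\omega+\ell\cdot\Omega$. Identities involving $N$ are understood on $X$, and additive constants are dropped.

### 3.1 The homological equation

Single out at most one mode $j\notin S$, and let $\eta$ denote the remaining variables of $\zeta$.

**Lemma 3.1.** *Let $R$ be flat on $D(s,r)$, polynomial in $(y,\zeta)$, and at most quadratic in $\eta$. Assume that its non-normal monomials have divisors of modulus at least $\gamma\langle k\rangle^{-\tau}$, where $r,\gamma\le1$. Dividing each of them by $i$ times its divisor defines a solution $F$ of $\{N,F\}=[R]-R$. On $D((1-\delta)s,r)$,*
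$$|\!|\!|X_F|\!|\!|:=\sup\|X_F\|+\sup_{\zeta\in X}\frac{\|X_F\|_X}{1+\|\zeta\|_X}\lesssim\gamma^{-1}(\delta r)^{-C}|R|,\tag{3.1}$$
*where $C$ depends only on $n$, $\tau$ and the degree of $R$.*

*On any smaller domain from which the flow $\Phi^t$, $0\le t\le1$, stays inside, $\Phi^t$ is admissible. For a perturbation $P$,*
$$(N+P)\circ\Phi^1=N+P\circ\Phi^1+\int_0^1([R]-R)\circ\Phi^t\,dt\tag{3.2}$$
*is again $N$ plus a perturbation. If $|\!|\!|X_F|\!|\!|\le1$, then $|\!|\!|\Phi^t-{\rm id}|\!|\!|\lesssim|\!|\!|X_F|\!|\!|$.*

*Proof.* By Cauchy's estimates, the coefficients of $R$ are $O(r^{-C}|R|e^{-s|k|}w^{\alpha+\alpha'})$. Conversely, since $\|\zeta\|$ is an $\ell^1$ norm, such coefficients define a bounded function on any narrower strip. By dominated convergence, flatness means the following: the coefficient of a fixed monomial times one variable of mode $b$ is $o(w_b)$, and times two such variables it is $o(w_b^2)$.

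A divisor equals $\sum a\ell_a+O(\langle k\rangle)$. So its modulus is
$$\gtrsim\gamma\langle k\rangle^{-\tau-1}\Big\langle\sum a\ell_a\Big\rangle.\tag{3.3}$$
It follows that the finitely many components of $X_F$ other than $\eta$ are bounded as claimed, and flat. The $\eta$ components are affine in $\eta$. Up to the factor on the right of (3.1), their constant term and their matrix are bounded by
$$\frac{w_a}{\langle a\rangle}\qquad\text{and}\qquad\frac{w_aw_b}{\langle a-b\rangle}.\tag{3.4}$$

The vector in (3.4) lies in $X$. By (2.3), the matrix is bounded on $E$ and maps $v^b$ to a vector of norm $o(1)$. To bound it on $X$, use
$$\langle a\rangle^{1/2}\langle b\rangle^{-1/2}\lesssim1+\langle a-b\rangle^{1/2}\langle b\rangle^{-1/2}.$$
Schur's test with weights $w_a$ handles the first term. The second gives a Hilbert–Schmidt matrix.

This proves (3.1), and also $\|X_F(\xi+v^b)-X_F(\xi)\|\to0$. Now apply Gronwall's inequality in $X$, and in $E$ to $\Phi^t(\xi+v^b)-\Phi^t(\xi)-v^b$. This gives the bounds on the flow and (2.4). On $X$ the flow is Hamiltonian, hence symplectic. Differentiating $N\circ\Phi^t$ gives (3.2), in which the integrand is flat. $\square$

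If $R$ is homogeneous of degree $q\ge3$, then $X_F$ vanishes at $y=\zeta=0$. The flow then exists on a smaller domain with no smallness assumption on $R$. If also $P^{(\le2)}=0$, the only change in degrees $\le q$ is the addition of $[R]-R$.

### 3.2 The KAM iteration

As in [BB], we describe the surviving parameters through the final frequencies.

**Proposition 3.2.** *Given $n,\tau$, there is $A>0$ such that the following holds for any $s,C_0$ and all sufficiently small $r$. Let $\Pi\subset\mathbb R^n$ be compact. Let $N+P$ depend holomorphically on $p$ in the complex $r$-neighborhood of $\Pi$, where $P$ is a perturbation on $D(s,r)$ and*
$$|\omega|\le C_0,\qquad|c_a|\le C_0w_a^2,\qquad|P|\le C_0,\qquad|P^{(\le2)}|\le\varepsilon\le r^A.$$
*Then there are real functions $\omega^*,c_a^*$ on $\Pi$ such that $\omega^*-\omega$ and $(c_a^*-c_a)/w_a^2$ have supremum and Lipschitz norms at most $\varepsilon^{1/2}$, with the following property. Suppose $p\in\Pi$ satisfies*
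$$|k\cdot\omega^*+\ell\cdot\Omega^*|\ge r\langle k\rangle^{-\tau}\quad\text{for all neutral }(k,\ell)\ne0,\ |\ell|\le2.\tag{3.5}$$
*Then there is an admissible $\Phi:D(s/2,r/2)\to D(s,r)$ with $(N+P)\circ\Phi=N^*+P^*$, where $P^*$ is a perturbation and*
$$(P^*)^{(\le2)}=0,\qquad|\!|\!|\Phi-{\rm id}|\!|\!|+|P^*-P|\le\varepsilon^{1/2}.$$

*Proof.* Put
$$\varepsilon_\nu=\varepsilon^{(3/2)^\nu},\qquad K_\nu=\varepsilon_\nu^{-1/A},\qquad\varrho_\nu=K_\nu^{-3\tau-9}\qquad(\nu\ge-1).$$
Then $K_0\ge1/r$ and $\varrho_{-1}\le r$. Let $D_\nu$ be $D(s,r)$ with both radii multiplied by $(1+2^{-\nu})/2$, and let $\Pi_{-1}=\Pi$.

Suppose $N_\nu+P_\nu$ is defined on $D_\nu$, for $p$ within $\varrho_{\nu-1}$ of $\Pi_{\nu-1}$. Suppose also that it obeys the hypotheses with $2C_0$ and $\varepsilon_\nu$. Let $\Pi_\nu\subset\Pi_{\nu-1}$ be the set where the divisors of $N_\nu$ with the indices in (3.5) have modulus at least $\frac r2\langle k\rangle^{-\tau}$ for $|k|\le K_\nu$. Within distance $\varrho_\nu$ of $\Pi_\nu$, these divisors change by
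$$O(K_\nu\varrho_\nu/\varrho_{\nu-1})=O(K_\nu^{-\tau-2}).$$
So the lower bound persists there with $r/4$ in place of $r/2$.

Write $\mathcal O(t)$ for a quantity bounded by $K_\nu^Ct$, after shrinking the domain by a fixed fraction of the gap between $D_\nu$ and $D_{\nu+1}$. Here $C$ depends only on $n,\tau$. This notation absorbs all losses from Cauchy's estimates and from (3.1).

For $q=0,1,2$ in turn, apply Lemma 3.1 with the same $N_\nu$. Take for $R$ the part $|k|\le K_\nu$ of the current $P^{(q)}$. The discarded Fourier tail is $\mathcal O(\varepsilon_\nu^2)$, and $X_F=\mathcal O(\varepsilon_\nu)$. By (3.2), $P$ is replaced by
$$P+[R]-R+\{P^{(\ge3)},F\}+\mathcal O(\varepsilon_\nu^2).$$
The bracket is $\mathcal O(\varepsilon_\nu)$ and contains only degrees greater than $q$. After the three steps, $P$ has therefore changed by $\mathcal O(\varepsilon_\nu)$, and $P^{(\le2)}$ is normal up to $\mathcal O(\varepsilon_\nu^2)$.

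Move this normal part, which is flat, into $N_{\nu+1}$. The increments of $\omega$ and $c_a/w_a^2$ are $\mathcal O(\varepsilon_\nu)$. By Cauchy's estimates, so are their Lipschitz norms on $\Pi_\nu$. Choosing $A=10C$ closes the induction.

Extend each increment from $\Pi_\nu$ to $\Pi$ with the same supremum and Lipschitz bounds, and sum the increments to define $\omega^*,c_a^*$. The tail of the sum from step $\nu$ on is $\mathcal O(\varepsilon_\nu)$. So (3.5) implies, by induction, that $p\in\Pi_\nu$ for all $\nu$.

For such $p$, the composed transformations increase $1+\|\zeta\|_X$ by at most a factor $2$. By Cauchy's estimates, consecutive compositions differ by $\mathcal O(\varepsilon_\nu)$ in the norm $|\!|\!|\cdot|\!|\!|$. They thus converge uniformly in $E$ and locally uniformly in $X$, and $P_\nu$ converges uniformly. The limits have all the stated properties. $\square$

### 3.3 A measure estimate

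Write $\|\cdot\|_{\mathbb T}$ for the distance to $\mathbb Z$.

**Lemma 3.3.** *Let $\omega,c_a$ be continuous real functions on a cube in $\mathbb R^n$ of side $\rho\le1$, with $|\omega|\lesssim1$ and $|c_a|\lesssim w_a^2$. Let $k\ne0$. Assume there is a direction along which all the functions $k\cdot\omega+\ell\cdot c$, $|\ell|\le L$, increase at a rate $\gtrsim1$. Then for $0<\delta\le1$,*
$$\operatorname{mes}\{p:\|k\cdot\omega+\ell\cdot c\|_{\mathbb T}<\delta\text{ for some }|\ell|\le L\}\lesssim|k|\,\delta^{\kappa_L}\rho^{n-1},$$
*where $\kappa_L\in(0,1]$ depends only on $L$.*

*Proof.* Each function comes near $O(|k|)$ integers. By Fubini's theorem, a single $\ell$ contributes $O(|k|\delta\rho^{n-1})$. This settles $L=0$.

For $L\ge1$, there are $O(\delta^{-1/2})$ vectors $\ell$ supported in $a\le\delta^{-1/(2L)}$. For any other $\ell$, removing one unit from its highest mode changes $\ell\cdot c$ by $O(\delta^{1/(10L)})$. Induction gives the result with $\kappa_L=\kappa_{L-1}/(10L)$. $\square$

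## 4. Frequency estimates and the choice of a new mode

We now formulate the induction hypothesis. A *good torus* on $S$ is an admissible map $\Psi$ from some $D(s,r)$ to the original phase space, with the following properties. It maps a neighborhood of $\{y=\zeta=0\}$ in real $X$ diffeomorphically onto an open set. Moreover $\mathcal E\circ\Psi=N+P$, where $|c_a|\lesssim w_a^2$, $P$ is a perturbation, and:

- **(G1)** $P^{(\le2)}=0$, $P^{(3)}$ does not depend on $y$, and the mean $M$ of $\partial_y^2P(\theta,0,0)$ is invertible.
- **(G2)** For every $L$ there are $k_L,\tau_L$ such that $\|k\cdot\omega+\ell\cdot c\|_{\mathbb T}\ge|k|^{-\tau_L}$ whenever $|\ell|\le L$ and $|k|\ge k_L$.
- **(G3)** For neutral $(k,\ell)\ne0$ with $|\ell|\le2$, the divisor is nonzero. If $|\ell|=1$, it is not an integer.

Applying (G2) to multiples of $k$ shows that
$$k\cdot\omega\notin\mathbb Z\qquad(k\ne0).\tag{4.1}$$

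Put $U(\theta)=\Psi(\theta,0,0)$. A symplectic diffeomorphism of $X$ preserves the weak form of Hamilton's equations and of their linearization. Hence $U(\theta+\omega t)$ solves (2.1), and by (G1) the linearized equation has the form required in section 1. The next lemma completes the proof that $U$ is a KAM torus.

**Lemma 4.1.** *For every $q$, $U$ is holomorphic with values in the domain of $H^q$ on $|\operatorname{Im}\theta|<s/2$. Its norm there is bounded in terms of $q,n,s$ and upper bounds for $|\omega|$ and $\sup\|U\|$.*

*Proof.* The Hermite coefficients of $U$ satisfy
$$az_a=i\omega\cdot\partial_\theta z_a-\sigma\int U^2\bar Uh_a,\tag{4.2}$$
and similarly for $\bar z_a$. The integral is $O(w_a)$, and initially $|z_a|\lesssim\langle a\rangle^{1/8}$. Using (4.2) twice, with Cauchy's estimates in $\theta$, gives $|z_a|\lesssim w_a/\langle a\rangle$.

So $U$ is bounded in $X\subset L^6$. Then $U^2\bar U$ is bounded in $L^2$, and (4.2) bounds $HU$ in $L^2$. For $d\le3$ and integers $q\ge1$, the domain of $H^q$ is an algebra. Each further use of (4.2) therefore gains one power of $H$. $\square$

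**Lemma 4.2.** *On a good torus, $\sigma c_j$ is strictly decreasing for large $j$, and $\sigma c_j\asymp j^{-1/2}$.*

*Proof.* Let $\mathbf f=(f,g)=\partial_{z_j}\Psi(\theta,0,0)$. Then $e^{-i\Omega_jt}\mathbf f(\omega t)$ solves the complexified linearized equation. That is, $\mathcal L\mathbf f=\Omega_jJ\mathbf f$, where
$$J=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad\mathcal L=H-iJ\omega\cdot\partial_\theta+\mathcal V,\qquad\mathcal V=\sigma\begin{pmatrix}2|U|^2&U^2\\\bar U^2&2|U|^2\end{pmatrix}.$$
The operator $\mathcal L$ is symmetric in $L^2(\mathbb T^n\times\mathbb R^d)^2$, where $\mathbb T^n$ has normalized measure. By (2.4) and Cauchy's formula, $\|\mathbf f-(h_j,0)\|=o(w_j)$, uniformly on $|\operatorname{Im}\theta|\le s/2$.

Write $\mathbf f=\mathbf f_{\rm in}+\mathbf f_{\rm out}$, where $\mathbf f_{\rm in}$ consists of the modes $j/2\le a\le2j$ of $f$. We claim that
$$\sup_\theta\|\mathbf f_{\rm in}-(h_j,0)\|_{\ell^1}=o(1),\qquad\|\mathbf f_{\rm out}\|_{L^2}=O(1/j).\tag{4.3}$$
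The first estimate follows from $w_a\asymp w_j$.

For the second, note that $\mathcal V\mathbf f$ is bounded in $L^2$ by Hölder's inequality. In the Hermite–Fourier basis, the rest of $\mathcal L-\Omega_jJ$ is multiplication by $a\mp(\Omega_j-k\cdot\omega)$. The coefficients for which this factor has modulus at least $j/4$ contribute $O(1/j)$. All other coefficients of $\mathbf f_{\rm out}$ have $|k|\gtrsim a+j$. They are $O(e^{-s|k|/2}/w_a)$, so their sum is exponentially small in $j$. This proves (4.3).

Let $\mathbf f'=(f',g')$ be the pair belonging to $j+1$, and let $T$ be the shift $h_a\mapsto h_{a+1}$. Since $[H,T]=T$, computing $\langle\mathbf f',\mathcal LT\mathbf f\rangle$ in two ways gives
$$(c_{j+1}-c_j)\langle J\mathbf f',T\mathbf f\rangle=2\langle g',Tg\rangle+\langle\mathbf f',[\mathcal V,T]\mathbf f\rangle.\tag{4.4}$$
By (4.3), the scalar product on the left is $1+o(1)$, and the first term on the right is $O(j^{-2})$.

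The commutator $[\mathcal V,T]$ is bounded. By Lemmas 2.1 and 4.1 its entries are $O(\langle a+b\rangle^{-3/2})$. In particular its rows and columns of index comparable to $j$ have $\ell^2$ norm $O(1/j)$. So every term involving $\mathbf f_{\rm out}$ or $\mathbf f'_{\rm out}$ is $O(j^{-2})$.

The remaining term equals $2\sigma(V_{j+1,j+1}-V_{jj})+o(j^{-3/2})$, where $V$ is the mean of $|U|^2$ over $\theta$. By Lemma 2.1, $j^{3/2}\sigma(c_{j+1}-c_j)$ has a strictly negative limit. Since $c_j\to0$, both assertions follow. $\square$

Fix $a_0>\max S$ beyond which $\sigma c_a$ is positive and strictly decreasing. For $t>0$, let $j(t)$ be the largest minimizer of $\sigma c_a+ta$ over $a\ge a_0$. Then $j(t)\to\infty$ as $t\to0$, so these integers form an infinite set $\mathcal J$. By construction,
$$2c_j\ne c_a+c_b\qquad(j\in\mathcal J,\quad a+b=2j,\quad a_0\le a<j).\tag{4.5}$$

**Lemma 4.3.** *Fix $C_1$. The following hold for all sufficiently large $j\in\mathcal J$.*

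*(a) Consider the divisors $k\cdot\omega+l\Omega_j+\ell\cdot\Omega$ with $(k,l,\ell)\ne0$ neutral, $\ell_j=0$ and*
$$|k|\le C_1,\qquad|l|\le C_1w_j^{-2},\qquad|\ell|\le2.$$
*They are bounded away from $0$. Those with $|\ell|=1$ are bounded away from $\mathbb Z$. The bounds may depend on $j$.*

*(b) Every neutral monomial which is cubic in $\zeta$ and contains $z_j$ or $\bar z_j$ has a divisor of modulus at least $\gamma\langle k\rangle^{-\tau_3}$. Here $\gamma>0$ does not depend on $j$.*

*Proof.* By (2.3) and Lemma 4.2, $lc_j=O(j^{-1/4})$ in (a). With (4.1), this gives, for large $j$,
$$k\cdot\omega+l\Omega_j\notin\mathbb Z\qquad\text{if }(k,l)\ne0.\tag{4.6}$$
We argue along sequences of counterexamples with $j\to\infty$. After passing to a subsequence, $k$ is fixed and $\ell=\ell^0+\ell^\infty$, where $\ell^0$ is fixed and the support of $\ell^\infty$ tends to infinity. Let $e_a$ denote the unit vectors.

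*The divisors in (a) are nonzero.* Suppose they vanish along a sequence. By (G3) and a change of sign, we may take $l>0$. The integer $lj+\sum a\ell_a$ is bounded, so we may assume it constant. Letting $j\to\infty$, we obtain
$$k\cdot\omega+\ell^0\cdot c\in\mathbb Z,\qquad lc_j+\ell^\infty\cdot c=0.$$
Also $\ell^\infty$ must have a negative entry.

If $\ell^\infty=-e_a$, then $a=lj+O(1)$ and $c_a=lc_j$. For $l=1$, monotonicity forces $a=j$, which is excluded. For $l\ge2$ we have $a>j$, which contradicts monotonicity.

Otherwise $|\ell^\infty|=2$ and $\ell^0=0$, so $k=0$ by (4.1). Neutrality gives $l=2$ and $\ell=-e_a-e_b$. Then $a+b=2j$ and $c_a+c_b=2c_j$, contrary to (4.5).

*Those with $|\ell|=1$ are not integers.* Suppose $k\cdot\omega+lc_j\pm c_a\in\mathbb Z$ along a sequence. By (G3), $l\ne0$. If $a$ is fixed, passing to the limit shows that $lc_j\in\mathbb Z$, which is false. If $a\to\infty$, then $k=0$ by (4.1). Neutrality gives $l=\mp1$ and $c_a=c_j$, which is again false.

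*The bounds are uniform in $\ell$.* Fix $j,k,l$. A sequence of distinct $\ell$ with bounded divisors has a subsequence of the form $e_a-e_b$, with $a,b\to\infty$ and $a-b\ne0$ fixed. The divisors then tend to $k\cdot\omega+l\Omega_j+a-b$, which is nonzero by (4.6). For $|\ell|=1$, neutrality gives $(k,l)\ne0$. The only accumulation point modulo $\mathbb Z$ is then the number in (4.6). This proves (a).

For (b), (G2) reduces us to finitely many $k$. Let $(k,\ell)$ now be the full index of the monomial. The case $|\ell|=1$ follows from (G3). Suppose $|\ell|=3$, so that $\ell_j\ne0$, and that the divisors tend to zero as $j\to\infty$. Then $\ell^\infty$ has entries of both signs, and $k\cdot\omega+\ell^0\cdot\Omega\in\mathbb Z$.

If $\ell^0=0$, this contradicts (4.1), because $\sum k_i$ is odd. Otherwise $|\ell^0|=1$ and $(k,\ell^0)$ is neutral, which contradicts (G3). $\square$

## 5. Proof of the Theorem

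### 5.1 The initial torus

**Proposition 5.1.** *For almost every $m\in(0,m_*)$, the circle $e^{-i\theta}\varphi_m$ is a good torus on $S=\{0\}$.*

*Proof.* Write $\varphi=\varphi_m$, $\hat\varphi=\varphi/\sqrt m$ and $H\varphi+\sigma\varphi^3=\mu\varphi$. Let
$$L_-=H-\mu+\sigma\varphi^2,\qquad L_+=L_-+2\sigma\varphi^2.$$
We use the following standard facts. The operator $L_+$ is invertible, $\ker L_-$ is spanned by $\varphi$, and both operators are positive definite on $\varphi^\perp$. Moreover $\mu$ and $\hat\varphi$ are analytic in $m\in[0,m_*)$, the latter in the domain of each $H^q$, and $\mu'\ne0$.

For small $m$ these follow from the implicit function theorem. Indeed $\mu=\sigma m\int h_0^4+O(m^2)$, and the lowest eigenvalue of $L_+$ is $2\mu+O(m^2)$. For $\sigma=1$ and any $m$, the positive minimizer is unique, by strict convexity of the energy in $|u|^2$ [LSY]. Positivity makes $\varphi$ the ground state of $L_-$, so $L_-\ge0$ and $L_+>0$. The implicit function theorem then gives analyticity, with $1/\mu'=2\langle\varphi,L_+^{-1}\varphi\rangle$.

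*Coordinates.* Let $O$ be the rotation, in the plane of $h_0$ and $\hat\varphi$, which takes $h_0$ to $\hat\varphi$. It is analytic in $m$, and $O-1$ has finite rank and a Schwartz kernel. The map
$$u=O\Big(\sqrt{m+y}\,e^{-i\theta}h_0+\sum_{a\ge1}z_ah_a\Big)$$
is admissible. By Lemma 2.2, it transforms $\mathcal E$ into $\sum az_a\bar z_a$ plus a perturbation.

Put $Y=y+\sum z_a\bar z_a$ and $\tilde\zeta=(e^{i\theta}z,e^{-i\theta}\bar z)$. The mass is $m+Y$, and the terms of degree $\le2$ are $\mu Y+Q(\tilde\zeta)$. Here $Q$ is the form of $L_+\oplus L_-$ on the real and imaginary parts of $\varphi^\perp$. So $Q$ is coercive on real $X$. Moreover
$$Q=\sum_{a\ge1}(a-\mu)z_a\bar z_a+Q_1.$$
By Lemma 2.1, $Q_1$ has real coefficients of size $O(\tilde w_a\tilde w_b)$, where $\tilde w_a=\langle a\rangle^{-1/4}=o(w_a)$.

*Diagonalization of $Q$.* Consider the eigenvalue problem
$$(\partial_{\bar z}Q,-\partial_zQ)=\lambda(z,\bar z).$$
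Let $b>b_0$, with $b_0$ large. Set $z_b=1$ and $\lambda=b-\mu+c$, with $|c|\le1/2$. Since $\sum_a\tilde w_a^2/\langle a-b\rangle$ is small, a Neumann series in $\ell^1(\tilde w)$ solves all the equations except the one for $z_b$. It gives entries of size
$$O(\tilde w_a\tilde w_b/\langle a-b\rangle).\tag{5.1}$$
The last equation sets $c$ equal to a holomorphic function of $c$ of size $O(\tilde w_b^2)$, so it has a unique solution. The construction is holomorphic in $m$, on a neighborhood independent of $b$, and real for real $m$.

Normalize these eigenvectors symplectically, which multiplies them by $1+O(\tilde w_b^2)$. Eigenvectors belonging to different $b$ are symplectically orthogonal. By the estimate following (3.4), they and their conjugates are the images of the coordinate vectors with $b>b_0$ under an operator close to the identity on $X$. So their closed span has codimension $2b_0$.

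The $Q$-orthogonal complement of this span is also its symplectic complement. There $Q$ is a positive form in finitely many variables, and Williamson's theorem diagonalizes it. The resulting eigenvectors have entries $O(\tilde w_a/\langle a\rangle)$, by the eigenvalue equation. We have obtained a symplectic isomorphism $B$ of $X$, with $B-1$ satisfying (5.1), such that
$$Q\circ B=\sum\lambda_az_a\bar z_a,\qquad\lambda_a>0.$$

Apply $B$ to $\tilde\zeta$ in the symplectic coordinates $(\theta,Y,\tilde\zeta)$. In the coordinates $(\theta,y,\zeta)$, this changes $y$ by a quadratic form with coefficients $O(\tilde w_a\tilde w_b)$, which is flat. So the map is admissible, and it preserves degrees. It produces $N+P$ with
$$\omega=\mu,\qquad\Omega_a=\lambda_a+\mu,\qquad c_a=O(\tilde w_a^2),\qquad P^{(\le2)}=0.$$

*Verification of (G1).* The terms $y\zeta$ have divisors $\pm\lambda_a$. Lemma 3.1 removes them, and its flow preserves $Y$. Up to terms of third order in $(y,\zeta)$, the function $\mathcal E-\mu Y$ is now $\frac12My^2+\sum\lambda_az_a\bar z_a$. Its Hessian is equivalent to $L_+\oplus L_-$, whose kernel has dimension one. Hence $M\ne0$.

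*Verification of (G2).* On a small interval of masses, the $c_a$ are uniformly Lipschitz and $\mu'$ stays away from zero. So Lemma 3.3 applies to all large $k$. The Borel–Cantelli lemma gives (G2) for almost every $m$.

*Verification of (G3).* The neutral divisors are $\ell\cdot\lambda$. So it suffices to show that the $\lambda_a$ are distinct and not integers.

Near any $m$, all the $\lambda_a$ can be labelled analytically on a common interval. For $a>b_0$ this was shown above, and for the finite block it is Rellich's theorem [K, Chapter II, §6]. The labels therefore continue over all of $[0,m_*)$. Near $m=0$,
$$\lambda_a=a+\sigma m\Big(2\int h_0^2h_a^2-\int h_0^4\Big)+O(m^2).$$
By [W, Lemma 2.1], $\sqrt2\int e^{-x^2}\psi_\alpha^2=t_\alpha:=4^{-\alpha}\binom{2\alpha}{\alpha}$, a decreasing sequence. For $d=1$, the ratio $\int h_0^2h_a^2/\int h_0^4$ is therefore $t_{2a}\le3/8$. For $d=3$ it is $2t_{2a+1}$, which equals $5/8$ for $a=1$ and is at most $63/128$ for $a\ge2$.

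The ratio is never $1/2$. So the $\lambda_a$ are distinct nonconstant analytic functions, and (G3) fails for at most countably many $m$. $\square$

### 5.2 Adding one frequency

**Proposition 5.2.** *Let $U$ be a good torus on $S$, of dimension $n$. There is $j\notin S$ with the following property. For small $\rho$, a subset of $[\rho,2\rho]^{n+1}$ of relative measure $1-O(\rho)$ parametrizes good tori $U_p$ on $S\cup\{j\}$. Their frequencies $\omega^*(p)$ are bi-Lipschitz in $p$. As $\rho\to0$,*
$$\omega^*(p)\to(\omega,\Omega_j),\qquad U_p(\theta,\theta_{n+1})\to U(\theta)\ \text{ in }\mathcal S,$$
*uniformly in $p$ and in the angles.*

*Proof.* Put $\tau=(n+3)/\kappa_2$ and $r=\rho^{2/\kappa_2}$. Let $L$ be a large integer depending only on $n$. We shall choose $j$ first and $\rho$ afterwards. Write $I=z_j\bar z_j$, and let $\eta$ denote the other variables of $\zeta$.

*Step 1: the twist.* Let $R$ be the part of $P^{(3)}$ that is at most quadratic in $\eta$. Remove it by Lemmas 3.1 and 4.3(b). The new part of degree four is
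$$P^{(4)}+G,\qquad G=\{P^{(3)}-\tfrac12R,F\}.$$
By (G1), $G$ is independent of $y$, and only $\zeta$ derivatives enter the bracket.

We estimate $G$ uniformly in $j$, for real $\theta$. Write $\partial_a$ for the derivative in $z_a$ or $\bar z_a$. By (3.3) and Lemma 4.3(b), a coefficient of $F$ on the modes $a,b,b'$ is
$$O\big(w_aw_bw_{b'}/\langle a\pm b\pm b'\rangle\big).$$
Hence, on $\|\zeta\|\le1$, we have $\sum_aw_a|\partial_aF|\lesssim1$ by (2.3). Also $|\partial_aP^{(3)}|+|\partial_aR|\lesssim w_a$. So $|G|\lesssim1$ there.

At $\zeta=v^j$, the first derivatives of $R$ and $P^{(3)}$ coincide, and we get
$$|G(\theta,v^j)|\lesssim\sum_a|\partial_aP^{(3)}(\theta,v^j)|\,w_a\Big(\frac1{\langle a\rangle}+\frac1{\langle a-2j\rangle}\Big).$$
This tends to zero as $j\to\infty$. For the second summand use (2.3). For the first use dominated convergence: $P^{(3)}$ is flat, so $\partial_aP^{(3)}(\theta,v^j)\to0$ for each fixed $a$.

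On the other hand, the profile of $P^{(4)}$ gives
$$P^{(4)}(\theta,y,v^j)\to P^{(4)}(\theta,y,0)+\tfrac\sigma2(v_1v_2)^2.$$
Write the normal terms of $P^{(4)}+G$ that are at most quadratic in $\eta$ as
$$\tfrac12M'(y,I)\cdot(y,I)+\sum_a\Gamma_a\cdot(y,I)\,z_a\bar z_a.$$
Since $v_1v_2=w_j^2I$, we have proved that
$$\Lambda^{-1}M'\Lambda^{-1}\to\begin{pmatrix}M&0\\0&\sigma\end{pmatrix},\qquad|\Lambda^{-1}\Gamma_a|\lesssim1,\qquad\Lambda=\operatorname{diag}(1,\dots,1,w_j^2).\tag{5.2}$$
In particular $M'$ is invertible for large $j$.

For $K=(k,l)\ne0$, let $\hat e$ be the unit vector along $\Lambda^{-1}M'K$, and put $e=\Lambda^{-1}\hat e$. By (5.2), $e\cdot M'K\gtrsim|\Lambda K|$ and $|e\cdot\Gamma_a|\lesssim1$. So there is $C_2$, independent of $j$, such that for every $L'\ge1$,
$$e\cdot\Big(M'K+\sum\ell_a\Gamma_a\Big)\gtrsim|\Lambda K|\qquad\text{if }|\ell|\le L',\ |\Lambda K|\ge C_2L'.\tag{5.3}$$
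Now fix $j\in\mathcal J$ so large that $w_j\le1$, that (5.3) holds, and that Lemma 4.3 applies with $C_1=\max(2C_2,k_{2L},2L)$. From here on, constants may depend on $j$.

*Step 2: Birkhoff normal form.* In degrees $4,\dots,2L$ successively, remove the non-normal terms that are at most quadratic in $\eta$. Lemma 3.1 applies, by (G2) when $|k|\ge k_{2L}$ and by Lemma 4.3(a) otherwise. On a fixed smaller domain, the perturbation becomes
$$Z(y,I)+\sum_aZ_a(y,I)z_a\bar z_a+P'+P''.$$
Here $Z$ and $Z_a$ are polynomials whose lowest terms are those found in Step 1, and the coefficients of $Z_a$ are $o(w_a^2)$. The function $P'$ vanishes to third order in $\eta$, and $P''$ contains only degrees greater than $2L$.

*Step 3: the KAM iteration.* For $p\in\Pi=[\rho,2\rho]^{n+1}$, introduce $n+1$ actions $y'$ by
$$(y,I)=p+y',\qquad z_j=\sqrt I\,e^{-i\theta_{n+1}},\qquad\bar z_j=\sqrt I\,e^{i\theta_{n+1}}.$$
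This map is admissible on $D(s',r)$, with $s'$ independent of $\rho$. It is holomorphic for $p$ within $r$ of $\Pi$.

Take $(\omega,\Omega_j)+\nabla Z(p)$ and $\Omega_a+Z_a(p)$ as the new frequencies. The terms of degree $\le2$ left in the perturbation all come from $P''$, which is $O(\rho^L)$ on this domain. For $L$ large, Proposition 3.2 applies with $\varepsilon=C\rho^L$. It gives
$$\omega^*(p)=(\omega,\Omega_j)+M'p+\cdots,\qquad c_a^*(p)=c_a+\Gamma_a\cdot p+\cdots,\tag{5.4}$$
where the omitted terms have supremum and Lipschitz norms $O(\rho)$, uniformly in $a$. In particular $\omega^*$ is bi-Lipschitz.

*Step 4: exclusion of parameters.* By (5.3) and (5.4), for small $\rho$ the hypothesis of Lemma 3.3 holds for all $L'$ and all $K$ with $|\Lambda K|\ge C_2L'$. Remove the parameters for which
$$\|K\cdot\omega^*+\ell\cdot c^*\|_{\mathbb T}<r\langle K\rangle^{-\tau}\quad\text{for some }|\ell|\le2,\ |\Lambda K|\ge2C_2.$$
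Their measure is
$$\lesssim r^{\kappa_2}\rho^n\sum_{K\ne0}|K|^{1-\tau\kappa_2}\lesssim\rho^{n+2}.$$

If $|\Lambda K|<2C_2$, the divisors differ by $O(\rho)$ from those of Lemma 4.3(a). So (3.5) and (G3) hold for all remaining parameters. By Lemma 3.3 and the Borel–Cantelli lemma, (G2) holds after the removal of a further null set.

*Step 5: the new torus is good.* The terms $y'\eta$ of $P^*$ are $O(\varepsilon^{1/2})$. Remove them by Lemma 3.1, using (3.5). This changes $P^*$ by $O(r^{-C}\varepsilon^{1/2})$, where $C$ depends only on $n$. The new twist matrix is therefore
$$M'+O(\rho)+O(r^{-C-2}\varepsilon^{1/2}).$$
For $L$ large and $\rho$ small, it is invertible. This is (G1).

This last map and the map of Proposition 3.2 are $C^1$-close to the identity in $X$ near the torus, by Cauchy's estimates. The new torus lies within $O(\sqrt\rho)$ of the old one in $X$, in the region where the previous changes of variables are diffeomorphisms. So the full composition is a good torus.

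Finally, $U_p\to U$ in $E$, uniformly on a strip independent of $\rho$. By Lemma 4.1, the $U_p$ are uniformly bounded in $\mathcal S$. Hence they converge in $\mathcal S$. $\square$

### 5.3 Conclusion

The ground state depends continuously on $m$. So by Proposition 5.1, the interior of $\mathcal U$ contains a good torus of dimension one. Apply Proposition 5.2 $n-1$ times, with small enough values of $\rho$. A bi-Lipschitz map sends sets of positive measure to sets of positive measure, so this proves (i) for (2.1).

For (ii), start from any of these tori and continue indefinitely. This gives good tori $U_n$ with frequencies $\omega^{(n)}$, and we regard each $U_n$ as a function on $\mathbb T^\infty$. Let $\delta_n>0$ be the smaller of
$$\min_{\substack{\theta,\theta'\in\mathbb T^n\\\operatorname{dist}(\theta,\theta')\ge1/n}}\|U_n(\theta)-U_n(\theta')\|_{L^2}\qquad\text{and}\qquad\min_{\substack{k\in\mathbb Z^n\\0<|k|\le n}}\frac{\|k\cdot\omega^{(n)}\|_{\mathbb T}}{|k|}.$$

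Fix $\epsilon>0$. We require that, after stage $n$, the total change of the embedding in the graph norm of $H^n$ be less than $\min(\delta_n/3,\epsilon2^{-n})$. We require the same of the first $n$ frequencies. This imposes finitely many conditions at each step, and Proposition 5.2 allows us to meet them.

Then $U_n$ converges uniformly in $\mathcal S$ to a continuous map $U$, and each frequency converges. By the choice of $\delta_n$, $U$ is injective, and $k\cdot\omega\notin\mathbb Z$ for every finitely supported $k\ne0$. The solutions $U_n(\theta+\omega^{(n)}t)$ converge to $U(\theta+\omega t)$ in $\mathcal S$, locally uniformly in $t$. So the limit solves (2.1). As $\epsilon\to0$, these tori tend to the one we started from.

All the embeddings commute with the gauge action. So returning to (1.1) replaces each frequency $\omega_i$ by $2\omega_i+d/2$. Since our nonresonance conditions hold modulo $\mathbb Z$, the new frequencies are rationally independent, and Diophantine when $n$ is finite. This proves the Theorem. $\square$

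*Proof of the Corollary.* The solutions on an infinite dimensional torus are uniform limits of quasi-periodic functions, and they lie in a compact subset of $\mathcal S$. Since $U$ is injective, its Fourier support generates the whole dual group of $\mathbb T^\infty$. The frequency module of these solutions therefore has infinite rank, so they are not quasi-periodic. The remaining statements are immediate from the Theorem. $\square$
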